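\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\title{Square-free values of $f(p)$, $\deg f\leq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $f\in\Z[x]$ have no repeated roots and no irreducible factor of degree greater than $6$. We show that $f(p)$ is square-free for the expected proportion of primes $p$. Over the integers, we obtain the expected asymptotic with a power saving. Nothing is assumed about the Galois group of $f$.
\end{abstract}
\maketitle

\section{Introduction}

A polynomial $f\in\Z[x]$ without repeated roots is expected to take square-free values as often as congruence conditions allow, both at integers and at primes. At integers, this was shown by Estermann \cite{Es} in degree $2$ and by Hooley \cite{Ho}, after Erd\H{o}s \cite{Er}, in degree $3$. Granville \cite{Gr} deduced the general case from the $abc$ conjecture.

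At primes, the cubic case is due to Helfgott \cite{He}, with an error term $o(N/\log N)$. Reuss \cite{Re} then saved an arbitrary power of $\log N$. A recent preprint of OpenAI \cite{OA} settles degree $4$ at integers, with error term $o(N)$. For sextics, it yields values free of fourth powers. A result for polynomials whose root field has a suitable Galois subfield of index $2$ is announced in \cite{ZJ}. We use none of these theorems as input.

We treat every degree up to $6$, whatever the Galois group.

\begin{main}
Let $f\in\Z[x]$ be a non-constant polynomial without repeated roots, all of whose irreducible factors have degree at most $6$. Then, for every $A>0$, the number of primes $p\leq N$ for which $f(p)$ is square-free equals
\begin{equation}\label{eq:primes}
\prod_q\Bigl(1-\frac{\rho_f(q^2)}{\phi(q^2)}\Bigr)\pi(N)+O_{f,A}\Bigl(\frac{N}{(\log N)^A}\Bigr),
\end{equation}
and the number of positive integers $n\leq N$ for which $f(n)$ is square-free equals
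\begin{equation}\label{eq:ints}
\prod_q\Bigl(1-\frac{\rho'_f(q^2)}{q^2}\Bigr)N+O_{f,\epsilon}(N^{0.9999+\epsilon}).
\end{equation}
Here $\rho_f(q^2)$ and $\rho'_f(q^2)$ count the roots of $f$ in $(\Z/q^2\Z)^*$ and in $\Z/q^2\Z$, respectively.
\end{main}

Each product is positive unless one of its factors vanishes. For instance, each of $p^6+2$ and $(p^7-1)/(p-1)$ is square-free for a positive proportion of primes $p$.

The proof starts, as in \cite{HB}, \cite{Re} and \cite{OA}, by factoring $n-\theta$ in a root field. This gives rational points on a variety $V$, to which we apply the real determinant method of Bombieri and Pila \cite{BP}, with $1/n$ as a small coordinate. For a sextic, the first application succeeds by the narrow margin $\frac67(8064/5^5)^{1/6}=1.0038\ldots>1$. Hence almost nothing may be lost on the auxiliary subvarieties it produces.

We avoid such losses by placing clusters of points from many subvarieties in a single determinant (\S\ref{sec:clusters}). This works when the subvarieties have large enough degree. Those that do not are classified in \S\ref{sec:geom} and handled in \S\ref{sec:box}. Most of the work in \S\ref{sec:geom} comes from allowing any transitive Galois group.

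Counting the critical values of $n$ on lines is an idea found in \cite{OA}. Our use of smooth charts goes back to \cite{PW}, and our use of leading exponents with the Brunn--Minkowski inequality to the theory of Okounkov bodies \cite{KK}. The method does not reach degree $7$, where the constant $1.0038$ becomes $0.905$.

\subsection{Notation}
The letters $p,q$ denote primes, and $\kappa=0.9999$. Implied constants may depend on $f$ and $\epsilon$. Varieties are taken over $\overline\Q$ and are irreducible. Inequalities between polynomials in $z$ are meant coefficient by coefficient.

\section{Reduction to counting points on a variety}\label{sec:red}

The main theorem will follow easily from this bound.

\begin{prop}\label{prop:tail}
Let $f\in\Z[x]$ be irreducible of degree $d\leq6$. Then there are $O(X^{\kappa+\epsilon})$ positive integers $n\leq X$ such that $q^2\mid f(n)$ for some prime $q>X^{1/2}$.
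\end{prop}

For $d\leq 2$ this is classical. The primes $q\leq X^{2/3}$ contribute $O(X^{2/3})$. The others lead to $O(X^{2/3})$ Pell-type equations $f(n)=kq^2$, each with $O(X^\epsilon)$ solutions. So let $3\leq d\leq6$. We may assume that $f$ is monic, that $X<n\leq2X$ with $X$ large, and that $q\gg X^{1/2}$.

Let $\theta$ be a root of $f$ and $K=\Q(\theta)$. Subscripts $1,\dots,d$ denote conjugates. The ideal $\mathfrak q=(q,n-\theta)$ has norm $q$, and $\mathfrak q^2\mid n-\theta$. By Minkowski's theorem there is an $\alpha\in\mathfrak q$ with $|\alpha_l|\asymp q^{1/d}$ for all $l$. Hence
\[\alpha^2\beta=c_0(n-\theta),\qquad \alpha,\beta\in\mathcal O_K,\]
where $c_0$ is a fixed positive integer. In an integral basis, $(\alpha,\beta)$ is a rational point of $\PP^{d-1}\times\PP^{d-1}$. Choose one such point for each $n$, and call the resulting set $S$. It lies on the variety $V$ given by
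\begin{equation}\label{eq:V}
\alpha_l^2\beta_l=P-\theta_lQ\qquad(1\leq l\leq d).
\end{equation}
Here $P,Q$ are forms of bidegree $(2,1)$ defined over $\Q$, and $n=P/Q$.

For a set $J$ of at least two indices, let $\PP_J$ have coordinates indexed by $J$. Define $V_J\subset\PP_J\times\PP_J$ by the equations \eqref{eq:V} with $l\in J$. Its affine cone maps to the $(P,Q)$-plane with fibres of dimension $|J|$, and these are tori off the lines $P=\theta_lQ$. So $V_J$ is an integral complete intersection of $|J|-2$ hypersurfaces of bidegree $(2,1)$. For the same reason, the $\alpha_l$ ($l\in J$) and the $P-\theta_lQ$ ($l\notin J$) are prime in its coordinate ring. Inverting the $\alpha_l$ gives a localised polynomial ring, so the coordinate ring is factorial by Nagata's criterion.

For $Z\subset V$, we always write $Y$ for the image of $Z$ in the $\alpha$-space. Call $Z$ \emph{admissible} if it is defined over $\Q$, meets $S$, and satisfies:
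\begin{itemize}
\item[(A1)] at some point of $Y$, exactly one of the $\alpha_l$ vanishes;
\item[(A2)] $n$ is non-constant on $Z$, and whenever $n=R(\varphi)$ with $\varphi\in\overline\Q(Z)$ and $R\in\overline\Q(t)$, the function $R$ has only one pole.
\end{itemize}
The Galois group permutes the indices transitively and preserves such a $Z$. We refer to this as \emph{symmetry}. For example, (A1) holds for every $l$.

Call a variety \emph{small} if it is given by equations of bounded degree and height $X^{O(1)}$ over a field of bounded degree. Components of intersections of small varieties are small.

\begin{lem}\label{lem:adm}
If $Z\subset V$ is small and not admissible, then all but $O(X^\epsilon)$ points of $S\cap Z$ lie on $O(1)$ small varieties of lower dimension.
\end{lem}
\begin{proof}
If $Z$ is not defined over $\Q$, intersect it with a conjugate. If $n$ is constant, then $|S\cap Z|\leq1$.

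By \eqref{eq:V}, at most one $\alpha_l$ vanishes where $Q\neq0$. So, if (A1) fails, then $Q$ vanishes on $Z$ wherever the norm $N\alpha$ does. The effective Nullstellensatz gives $cQ^k\in(I(Z),N\alpha)$ over $\Z$, with $0<|c|\leq X^{O(1)}$. Hence $q\mid cc_0$. This leaves $O(1)$ primes $q$, and $O(1)$ values of $n$ for each.

Finally, let $n=R(\varphi)$, where $R$ has poles at $0$ and $\infty$. Fibres of $\varphi$ are contained in fibres of $n$, so $R$ and $\varphi$ have bounded degree. By elimination, we may take their coefficients to have height $X^{O(1)}$ and to lie in a field $k$ of bounded degree. Off a small hypersurface, the value of $\varphi$ at a point of $S$ is a root in $k$ of a polynomial over $\mathcal O_k$ whose first and last coefficients are fixed and non-zero. This leaves $O(X^\epsilon)$ fractional ideals $(\varphi)$, each with $(\log X)^{O(1)}$ generators of height $X^{O(1)}$.
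\end{proof}

\section{Subvarieties of low degree}\label{sec:geom}

Let $Z\subset V$ be admissible, of dimension $e$. Let $H,H'$ be the hyperplane classes in $\alpha$ and in $\beta$. Put
\[\delta_k=H^{e-k}H'^k\cdot Z,\qquad\delta=\sum_k\delta_kz^k,\qquad\Delta_b=(2H+bH')^e\cdot Z,\qquad\omega=1+2z.\]
Call $Z$ a \emph{graph} if $\dim Y=e$, that is, if $\delta_0>0$. Otherwise $Z$ is a \emph{cylinder}: it is birational to the product of $Y$ and the $n$-line, and $\delta_1=\deg Y$. Put
\[\lambda_b=\Delta_b^{1/e}\ \text{ for graphs},\qquad\lambda_b=\bigl(\Delta_b/(eb)\bigr)^{1/(e-1)}\ \text{ for cylinders}.\]
We say that $Z$ is \emph{large} if
\begin{equation}\label{eq:large}
\lambda_{1/100}\geq2\sqrt3\quad\text{or}\quad\lambda_{1/2}\geq94.5^{1/3}\quad\text{or}\quad\lambda_1\geq d+0.005.
\end{equation}
We say that $Z$ is \emph{special} if it is one of the following:
\begin{itemize}
\item[(i)] a cylinder over a linear space (this includes $V$);
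\item[(ii)] a hypersurface in $V$ of bidegree $(i,j)$ with $i+2j\leq3$;
\item[(iii)] for $d=6$, a cylinder over a quadric threefold;
\item[(iv)] for $d=6$, a graph over a hyperplane, with $\delta_0=1$ and $\delta\geq\omega^4$, on which the $\beta_l$ are linearly dependent.
\end{itemize}

\begin{prop}\label{prop:class}
Every admissible variety is large or special.
\end{prop}

The idea is that $\beta_l=(n-\theta_l)/\alpha_l^2$ has a pole along $\alpha_l=0$ unless $n$ ramifies there. Poles and ramification both raise the degree.

\subsection{Lower bounds for degrees}
We work on a smooth model of $Z$ on which all the projections are morphisms. A superscript $J$ means that only the coordinates indexed by $J$ are used. The classes $H^J,H'^J$ are nef, and $H-H^J$, $H'-H'^J$ are effective. Hence $\delta\geq\delta^J$.

\begin{lem}\label{lem:proj}
If $|J|=e+1$, then $\delta^J=(j+iz)\omega^{e-1}$ for some integers $i,j\geq0$. In particular $\Delta_1\geq(i+2j)C_e$, where
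\[(C_1,\dots,C_5)=(1,6,40,280,2016).\]
If $Z$ is an admissible graph and $e=d-2$, then $(i,j)$ does not depend on $J$, $j\geq1$, and $i=0$ forces $j$ to be even.
\end{lem}
\begin{proof}
By factoriality, the push-forward of $Z$ to $V_J$ is zero or the divisor of a form, of bidegree $(i,j)$ say. B\'ezout's theorem gives the formula. This part does not need admissibility.

For $e=d-2$, the first two claims hold by symmetry. If $i=0$, then any $d-1$ of the $\beta_l$ satisfy an equation, so $\beta$ has positive-dimensional fibres on $Z$. These must be the irreducible curves $\alpha_l^2=(n-\theta_l)/\beta_l$. Thus $Z$ is stable under $\alpha_d\mapsto-\alpha_d$.
\end{proof}

For a prime divisor $D$ with valuation $v$, put
\[a_l=v(\alpha_l)-\min_av(\alpha_a),\qquad t_l=\max(0,v(n-\theta_l)).\]
At most one $t_l$ is positive. The \emph{defect} of $D$ is $\max_l(2a_l-t_l)\geq0$. The class $2H+H'$ is represented by the polar divisor of $n$ plus $\sum_D\mathrm{defect}(D)D$. So, if $\nu$ is the $H$-degree of a fibre of $n$,
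\begin{equation}\label{eq:d1}
\delta_1=\nu-2\delta_0+\sum_D\mathrm{defect}(D)\,H^{e-1}\cdot D.
\end{equation}
Call $D$ \emph{pure} if it maps onto a divisor of $Y$ and exactly one $a_l$ is positive. By (A1), there are pure divisors for every $l$.

Let $Z$ be a graph with $e\geq2$. A \emph{basis} is a set $J$ of size $e+1$ with $j\geq1$. Note that $j$ is the degree of $\alpha:Z\to\PP_J$. Call $D$ \emph{interior} if it maps onto a hypersurface of $\PP_J$ other than a coordinate hyperplane. An interior $D$ is a \emph{zero of $\alpha_l$} if $v(\alpha_l/\alpha_a)>0$ for $a\in J$. It is a \emph{pole} if $v(\alpha_l/\alpha_a)<0$ for some $l$. Each $\alpha_l$ with $l\notin J$ has a zero, by (A1) applied to the image of $Y$ in $\PP_{J\cup\{l\}}$.

\begin{lem}\label{lem:incr}
(a) Let $J$ be a basis. Then $\delta-\delta^J$ is at least the sum of the following terms over all interior divisors:
\[\omega^{e-2}\ \text{for a pole};\qquad\text{otherwise, }z\omega^{e-1}\ \text{for defect }1,\quad2z\omega^{e-2}\ \text{for defect}\geq2.\]
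(b) Let $I$ be a set of at least two indices, and let $l\notin I$. Then $\delta\geq\sum_Da_l\,\delta^I(D)$, where $D$ runs over divisors of defect $0$ with $a_l>0$ and $a_k=0$ for all $k\in I$. On such a divisor, the $\beta_k$ ($k\in I$) are proportional to $(\theta_l-\theta_k)\alpha_k^{-2}$.
\end{lem}
\begin{proof}
(a) Write $H=H^J+E$ and $H'=H'^J+E'$. Poles occur in $E$. Any other interior divisor occurs in $E'$ with multiplicity its defect, and does not occur in $E$. Replacing factors one at a time, we get
\[\delta\geq\delta^J+\sum_{\text{poles}}\delta^J(D)+z\sum_{\text{others}}\mathrm{defect}(D)\,\delta^J(D).\]
Each interior $D$ dominates $\PP_I$ for some $I\subset J$ of size $e$, so $\delta^J(D)\geq\omega^{e-2}$ by Lemma \ref{lem:proj}. If the defect is $1$, then $n=\theta_l$ on $D$ for some $l\notin J$. The image of $D$ in $V_I$ then has bidegree $(2,1)$, and $\delta^J(D)\geq\omega^{e-1}$.

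(b) The class $H^{I\cup\{l\}}-\sum a_lD$ is effective, and $\beta_l/\beta_k$ has no pole along these $D$.
\end{proof}

\begin{lem}\label{lem:mult}
Let $J$ be a basis, $l\notin J$, and $D$ an interior divisor.

(a) If $j=1$ and $i\leq1$, then $t_l\leq1$.

(b) If $i=0$, $j\leq2$ and $t_l\geq j$, then $\delta^J(D)\geq(4+4z)\omega^{e-2}$.
\end{lem}
\begin{proof}
(a) On $Z$ we have an irreducible relation $\sum_{b\in J}g_b(\alpha)\beta_b=0$ with $\deg g_b=i$. Solving for $n$, we see that $t_l\geq2$ would give a repeated non-monomial factor $\Gamma$ of
\[G=\sum_b(\theta_b-\theta_l)g_b\alpha_b^{-2}.\]
There is no such factor if $G=\sum c_b\alpha_b^{-2}$ or $G=\sum c_b\alpha_b^{-1}$. So $G=\sum c_{ab}\alpha_a\alpha_b^{-2}$, with $c_{ab}\neq0$ for some $a\neq b$.

Regard $G$ as a Laurent polynomial in $\alpha_a$. Its top coefficient has no repeated factor, so $\Gamma$ involves $\alpha_a$. Its bottom coefficient is then a linear form or a constant. Hence $\Gamma$ is linear in $\alpha_a$ with monomial coefficients. Thus $\Gamma=m-c$ for a Laurent monomial $m$ of degree $0$, up to a unit.

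Every line parallel to the exponent of $m$ now contains none, or at least three, of the exponents of $G$. These exponents lie within $\ell^1$-distance $6$ of one another. This forces $m=\alpha_1/\alpha_2$, say, and $c_{ab}=0$ unless $a,b\in\{1,2\}$. Then $(n-\theta_1)/(n-\theta_2)=-g_2\alpha_1^2/(g_1\alpha_2^2)$, so $n=R(m)$ with $r=\deg R\leq3$. The map $R$ ramifies over $r-1$ of the values $\theta_1,\theta_2$, and over $\theta_l$. By (A2), it is totally ramified over $\infty$. Its total ramification is at least $2r-1$, against Riemann--Hurwitz.

(b) The image of $Z$ in $V_J$ is given by an equation in $\beta$ alone. Also, $(\beta,n)$ are \'etale coordinates on $V_J$ at the general point of the image of $D$. So $n-\theta_l$ vanishes simply there on the normalised image of $Z$. As $t_l\geq j$, the map from $Z$ to this image has degree $j$, and the equation is linear: $\sum c_b\beta_b=0$. It has at least three terms, since otherwise $n$ would be a quadratic function of some $\alpha_a/\alpha_b$ with two poles. So $D$ maps onto an irreducible hypersurface $\sum c'_b\alpha_b^{-2}=0$ with at least three terms. With exactly three terms, this hypersurface has $\delta^J=(4+4z)\omega^{e-2}$. Further terms only increase the mixed volumes involved.
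\end{proof}

\begin{lem}\label{lem:ord}
Let $Z\to Y$ be birational and $e\geq2$, with $Z$ not necessarily admissible. Suppose that a general surface section of $Y$ is smooth, and that the curves $\alpha_l=0$ on it are smooth, irreducible and pairwise transversal. Suppose that each curve contains $k_2$ double and $k_3$ triple points of their union, and no others, and that $t=\min(t_l,2)$ is the same for all of them. Then $\delta_1=\nu-2\delta_0+d(2-t)\delta_0$. If $t=1$, then $\nu\geq k_2+k_3$. If $t=2$, then
\[\nu\geq2k_2+3k_3,\qquad4\delta_0+4\delta_1+\delta_2\geq d\,(2k_2+8k_3/3).\]
\end{lem}
\begin{proof}
The first claim is \eqref{eq:d1}. On the surface, write $n=P_0/Q_0$ with $P_0,Q_0$ coprime sections of a line bundle. Then $\alpha_l^t\mid P_0-\theta_lQ_0$. If $t\geq1$, both sections vanish to order at least $t$ at each multiple point. If $t=2$, they vanish to order at least $3$ at triple points, because the squares of three distinct linear forms in two variables are independent. Restricting $Q_0$ to $\alpha_l=0$ gives the bounds on $\nu$.

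Let $t=2$, and let $\mathfrak b$ be the ideal generated by the $(P_0-\theta_lQ_0)/\alpha_l^2$. Then $4\delta_0+4\delta_1+\delta_2$ is the sum over all points of $\mathrm{mult}(P_0,Q_0)-\mathrm{mult}(\mathfrak b)\geq0$. At a multiple point with maximal ideal $\mathfrak m$, we have $(P_0,Q_0)\subset\mathfrak m^2\mathfrak b$. The term there is thus at least $4+4\operatorname{ord}\mathfrak b$. This is at least $4$ at a double point and at least $8$ at a triple point.
\end{proof}

We record two consequences of symmetry for graphs with $e\geq2$. First, by (A1), no two $\alpha_l$ are proportional on $Y$. So two distinct pencils of linear forms share at most one $\alpha_l$, and by symmetry no pencil contains four. Let $k$ be the number of linearly dependent triples containing a given $\alpha_l$. Counting pairs gives $k=0$ for $d\leq5$ and $k\leq2$ for $d=6$. If $k=2$, then $Y$ is a plane. If $k=1$, then $Y$ lies in a $\PP^3$.

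Second, a quadric $Y$ of codimension $2$ lies in a unique hyperplane, which involves every coordinate. After scaling, $Y$ is given by
\begin{equation}\label{eq:quad}
\sum_l\alpha_l=0,\qquad\sum_{a<b}c_{ab}\alpha_a\alpha_b=0.
\end{equation}
If $\delta_0=2$ and $c_{ab}\neq0$, the complement of $\{a,b\}$ is a basis with $j=2$.

\subsection{Proof of Proposition \ref{prop:class}}
A hypersurface of $V$ with $i+2j\geq4$ is large by Lemma \ref{lem:proj}. So assume $e\leq d-2$.

\smallskip\emph{Step 1: cylinders.}
We have $\lambda_b\geq2(\deg Y)^{1/(e-1)}$. This deals with curves $Y$ of degree at least $2$ and surfaces $Y$ of degree at least $3$.

If $Y$ is linear or a quadric, choose $J$ of size $e+1$ whose coordinates span the linear forms on $Y$. Pure divisors have defect at least $2$ and $\delta^J(D)\geq z\omega^{e-2}$. The proof of Lemma \ref{lem:incr}(a) therefore gives
\begin{equation}\label{eq:cyl}
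\delta\geq(\deg Y)\,z\omega^{e-1}+2(d-1-e)z^2\omega^{e-2}.
\end{equation}
For a quadric surface this yields $\Delta_1\geq96$ if $d=5$ and $\Delta_1\geq112$ if $d=6$, so $Z$ is large.

There remain threefolds $Y\subset\PP^5$ of degree $g\geq3$. It suffices to show that $16g+6\delta_2+\delta_3\geq189$. As $Y$ is not linear, symmetry gives $i\geq2$, so $\delta_3\geq24$. Over a general curve section of $Y$, the fibres of $Z$ are lines with Pl\"ucker coordinates $(\theta_a-\theta_b)(\alpha_a\alpha_b)^{-2}$. At most three $\alpha_l$ vanish at any point of this curve. Hence $\delta_2=8g-2s$, where $s$ is the sum over its points of the third largest $a_l$. By (A1), $3s\leq6(g-1)$, so $\delta_2\geq20$ if $g\geq4$.

Let $g=3$ and $s>0$. Then $Y$ contains a Galois orbit of coordinate planes, with no common point. So $Y$ spans $\PP^5$ and is a rational normal scroll \cite{EH}. It is not a cone, since all planes on such a cone contain the vertex. Thus it is smooth and its planes are disjoint. This gives $s=2$, and again $\delta_2\geq20$.

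\smallskip\emph{Step 2: graphs with $e=1$ or $\delta_0=1$.}
A curve with $\delta_0\geq2$ is large. For a curve with $\delta_0=1$, \eqref{eq:d1} gives $\Delta_1=\nu+d(2-t)$, with $t$ as in Lemma \ref{lem:ord}. If $t=2$, then (A2) and Riemann--Hurwitz give $\nu\geq d+1$. So $\Delta_1\geq d+1$ in all cases.

Let $\delta_0=1$ and $e\geq2$. Lemma \ref{lem:ord} applies with $k_3=k$ and $k_2=d-1-2k$. For a basis $J$, formula \eqref{eq:d1} on $V_J$ gives
\[i=\nu-2e+(e+1)(2-t).\]
For $d\leq5$ it follows that $i\geq d-e$, and $Z$ is large.

Let $d=6$, so that $k\leq4-e$. If $t\leq1$, then $i\geq2$, and by Lemma \ref{lem:incr}(a) each $l\notin J$ adds at least $C_e$ to $\Delta_1$. Thus $\Delta_1\geq42,240,1400$ for $e=2,3,4$. If $t=2$, then $i\geq6-e$, and we argue as follows.
\begin{itemize}
\item For $e=2$, Lemma \ref{lem:ord} gives $\Delta_1\geq60-8k\geq44$.
\item For $e=3$, we are done if $i\geq4$. If $i=3$, then $\delta_1=7$ and $\delta_3\geq12$, and Lemma \ref{lem:ord} gives $\delta_2\geq20$. So $\Delta_1\geq224$.
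\item For $e=4$, we are done unless $i=2$ and $\nu=10$.
\end{itemize}
In this last case, write $n=P_0/Q_0$ on $Y=\PP^4$. On $\alpha_l=0$ we must have $(P_0,Q_0)=c_l(\theta_l,1)\prod_{a\neq l}\alpha_a^2$ for a constant $c_l$. Subtract the sum of these six pairs from $(P_0,Q_0)$, and divide by $\prod\alpha_l$. We obtain quartics $P_1,Q_1$ with $\alpha_l\mid P_1-\theta_lQ_1$ for all $l$. On each $\alpha_l=0$ they have five distinct linear factors, so they are zero. Hence $\sum c_l\beta_l=0$, and $Z$ is of kind (iv).

From now on, $Z$ is a graph with $e\geq2$ and $\delta_0\geq2$. If $e=2$ and $\delta_0\geq3$, it is large by the first test in \eqref{eq:large}.

\smallskip\emph{Step 3: $d\leq5$.}
If $e=d-2$, Lemma \ref{lem:proj} gives $i+2j\geq3$. With $\delta_0\geq2$, this yields $\Delta_1\geq18$ for $d=4$ and $\Delta_1\geq128$ for $d=5$. If $(d,e,\delta_0)=(5,2,2)$, take a basis with $j=2$, so that $\Delta_1\geq24+6i$. If $i=0$, a zero of $\alpha_l$ must be a pole or have positive defect; otherwise Lemmas \ref{lem:incr}(b) and \ref{lem:mult}(b) would give $\delta_0\geq4$. So $\Delta_1\geq28$. From now on, $d=6$.

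\smallskip\emph{Step 4: $e=2$ and $\delta_0=2$.}
By the second test, it suffices to show that $\delta_1\geq7$, or that $\delta_1\geq6$ and $\delta_2\geq4$.

Let $Y$ be a plane. If some pure divisor has positive defect, then symmetry and Lemma \ref{lem:incr}(a) give $\delta_1\geq4+3$. Otherwise, note that the line $\alpha_1=0$ meets the other five in at least three points. Lemma \ref{lem:incr}(b) then gives $\delta_1\geq8$.

Let $Y$ be a quadric containing a line on which two $\alpha_l$ vanish. Then each section $\alpha_l=0$ consists of one such line and one pure line. The planes $\alpha_l=0$ have no common point, so $Y$ is smooth. The non-pure lines split the indices into two triples or three pairs. They lie in one ruling: in the first case they are disjoint, and in the second they are permuted transitively. They contribute at least $4$ to \eqref{eq:d1}. If the pure lines have positive defect, then $\delta_1\geq1-4+4+6=7$. If not, then on a general line of the non-pure ruling, $n$ takes the values $\theta_l$ doubly at six fixed points. Either this function is the same on all these lines, and has degree at least $7$ by (A2); or it varies, and has degree at least $6$, as one sees by subtracting two of them. In both cases $\delta_1\geq\nu\geq7$.

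Finally, let $Y$ be a quadric with no such line. Then $\delta_1=\nu-4+6s$, where $s$ is the total degree of the defects on $\alpha_1=0$. We are done if $s\geq2$. If $s=1$, then $Y$ is smooth, and each section $\alpha_l=0$ is a pair of lines, with $t_l=1$ on one and $t_l\geq2$ on the other. Riemann--Hurwitz on the two rulings gives $2\nu-4\geq6$, so $\delta_1\geq7$.

Let $s=0$. On a general line of either ruling, $n$ ramifies over all six $\theta_l$, so it has degree at least $4$. If the degree is $4$, there is no other branching, and there are only finitely many such covers. Normalising a coordinate $\varphi$ on the lines by three of the ramification points, we would get $n=R(\varphi)$ with four poles, against (A2). Hence $\nu\geq10$ and $\delta_1\geq6$.

In the plane $\alpha_1=0$, the other coordinates cut out at least four distinct lines, not all concurrent. One of them carries three intersection points. It does not lie on $Y$, so one of these points is off $Y$. Projection from that point gives a basis with $j=2$. By \eqref{eq:d1}, $4+i=\delta_1^J=\delta_1$. Thus $\delta_2\geq2i\geq4$.

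\smallskip\emph{Step 5: $e=3$.}
Put $T=4\delta_1+\delta_2$, so that $\Delta_{1/2}=8\delta_0+3T/2+\delta_3/8$. It suffices to have $T\geq53,47,42$ when $\delta_0=2$, $\delta_0=3$, $\delta_0\geq4$, respectively. A basis gives $T\geq20j+8i$. By Lemma \ref{lem:incr}(a), a pole or a defect $1$ adds at least $8$, and a larger defect adds at least $12$. We may assume that $j\leq2$ for every basis.

\emph{Suppose that some basis has $j=2$.} We may assume $i\leq1$. If $\delta_0\geq3$, only $i=0$ needs attention. A zero of $\alpha_l$ then either adds $8$ to $T$, or gives $\delta\geq4+12z+8z^2$ by Lemmas \ref{lem:incr}(b) and \ref{lem:mult}(b). Either is enough.

Let $\delta_0=2$. Then $Y\to\PP_J$ is finite, so the pure divisors for $l\notin J$ are interior. If some pure divisor has positive defect, then $T\geq56$. Assume not. Then $i=1$ by the argument just given, so $\delta\geq2+9z+12z^2+4z^3$. It now suffices to show that $\delta_1\geq10$ or $\delta_2\geq16$. We apply Lemma \ref{lem:incr}(b) to $\alpha_1=0$, with $I=\{2,\dots,6\}$.

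If $Y$ is linear, then $k\leq1$, and we get $\delta_1\geq4(4-k)\geq12$. Otherwise $Y$ is as in \eqref{eq:quad}. The pairs with $c_{ab}=0$ form a vertex-transitive graph on six vertices, other than the complete graph. It has no complete subgraph on four vertices, so all components of $\alpha_1=0$ are pure. The lines in this surface on which two more coordinates vanish correspond to triangles avoiding the vertex $1$. There is at most one such triangle, unless the graph is an octahedron. With at most one, the map $(\alpha_k^{-1})_{k\in I}$ has degree at least $8-2$ on a general conic section, so $\delta_1\geq12$. In the octahedral case, the surface is $\alpha_3\alpha_4=c\alpha_5\alpha_6$, with $\alpha_2=-\alpha_3-\dots-\alpha_6$. The same map is then given by $(2,2)$-forms with four simple base points, so $\delta_2\geq4(8-4)=16$.

\emph{Suppose that every basis has $j=1$.} Then $Z\to Y$ is birational. By symmetry, $Y$ is not a cone with a coordinate point as vertex. Let $\Phi_l$ be the equation of its projection forgetting $\alpha_l$. The $\Phi_l$ have degree at most $1$ in each variable. They all have the same total degree $g\geq2$ and the same number of terms.

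If $Y$ lay in a hyperplane, say $\sum\alpha_l=0$, then $\Phi_6$ would have multiplicity at least $g-1$ at every point with just two non-zero coordinates $\alpha_a=-\alpha_b$. This would kill each term containing $\alpha_a\alpha_b$. So $Y$ spans $\PP^5$, and $\delta_0\geq3$.

Some variable occurs in two terms of $\Phi_6$. Otherwise $\Phi_6$ would be a binomial, against (A1). So some basis has a pole. Take any such basis, say $J=\{1,2,3,4\}$, with $\alpha_5$ having a pole. Write $\alpha_5=A_5/B_5$ and $\alpha_6=A_6/B_6$ in lowest terms on $\PP_J$.

Attach to each non-monomial irreducible factor of $A_5B_5A_6B_6$ the vector of orders of $(\alpha_5,\alpha_6)$, which lies in $\{0,\pm1\}^2$. By (A1), the cone these vectors span contains $(1,0)$ and $(0,1)$. In particular, one factor is not a pole. If there were only two factors $\Gamma,\Gamma'$, their vectors would be $(1,0)$ and $(-1,1)$. Up to monomials, we would have $A_5=\Gamma$, $B_5=A_6=\Gamma'$ and $B_6=1$. Then $\Phi_6$ would have more terms than $\Phi_5$. So there are at least three factors.

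If $i\leq1$, each factor adds at least $8$ to $T$, by Lemma \ref{lem:mult}(a). If $i=0$, a non-pole adds at least $12$, by Lemma \ref{lem:mult}(b) and the proof of Lemma \ref{lem:incr}(a). So $T\geq48$ if $i\leq1$. If $i\geq2$, then $T\geq28+8i$. Only the case $i=2$, $\delta_0=3$ is left.

In that case $Y$ is a cubic scroll \cite{EH}. Let $\Pi$ be a general plane of its ruling. By symmetry, the $\alpha_l$ cut out either six distinct lines or three on $\Pi$. If there are six, Lemma \ref{lem:ord} applies to $\Pi$ with $k_3\leq2$, and gives $H\cdot H'\cdot\Pi\geq6$. On a hyperplane section of $Y$, the class $H-2\Pi$ is effective. Hence $\delta_1\geq12$ and $T\geq48$.

If there are three, we may assume that $\alpha_1/\alpha_2$, $\alpha_3/\alpha_4$ and $\alpha_5/\alpha_6$ are constant on $\Pi$. Then $\{1,2,3,5\}$ is a basis, and $\alpha_4/\alpha_3$ and $\alpha_6/\alpha_5$ are rational functions of $\alpha_1/\alpha_2$. By (A1) for $\alpha_3$ and $\alpha_5$, this basis has two distinct poles. So $T\geq52$ if it has $i\geq2$, and the case $i\leq1$ was treated above.

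\smallskip\emph{Step 6: $e=4$.}
We need $\Delta_1\geq1301$, so we may assume $i+2j\leq4$. A pole adds at least $240$ to $\Delta_1$, and a positive defect adds at least $280$. Take $J=\{1,\dots,5\}$.

If $i=0$, then $j=2$ and $\Delta_1^J=1120$. A zero of $\alpha_6$ either has positive defect, or gives $\delta\geq(4+4z)\omega^2$ and $\Delta_1\geq1600$.

Otherwise $j=1$ and $i\in\{1,2\}$. If $i=1$, a zero of $\alpha_6$ has positive defect, by Lemma \ref{lem:mult}(a). So, for either value of $i$, a pole gives $\Delta_1\geq1360$.

If there is no pole, each variable occurs in just one term of the equation of $Y$. This equation is neither linear nor a binomial, so after scaling it is $\alpha_1\alpha_2+\alpha_3\alpha_4+\alpha_5\alpha_6=0$. Lemma \ref{lem:ord} applies with $k_2=2$, $k_3=4$. If $t=0$, then $\delta_1\geq21$ and $\delta\geq(1+z)\omega^3$, so $\Delta_1\geq1304$. If $t=1$, then $\delta_1\geq14$, and $\delta\geq\omega^4$ by Lemma \ref{lem:incr}(a). If $t=2$, then $i=2$, so $\delta\geq\omega^4$, and $4\delta_0+4\delta_1+\delta_2\geq88$. Both of these cases give $\Delta_1\geq1328$. \qed

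\section{Determinants in a box}\label{sec:box}

Special varieties may be nearly singular at the points we care about. We shall see that their multiplicity is too low for this to matter.

Split $S$ into $O(1)$ parts. We may then assume that the $\alpha$-coordinates of its points are $\alpha(u)$, $u\in(0,1)^{d-1}$. Here $u$ is a real affine coordinate system, and $|\alpha_l(u)|\asymp1$ near the cube. Put $\tau=1/n$. A form $F$ of bidegree $(2M,M)$ equals $P^MF(u,\tau)$ on $V$, where
\[F(u,\tau)=F\bigl(\alpha(u),(1-\theta\tau)\alpha(u)^{-2}\bigr).\]
A \emph{$\mu$-box} is the product of a cube of side $X^{-\mu}$ in $u$ with the interval $0<\tau<1/X$. We identify it with its affine parametrisation by $(0,1)^d$.

Fix a special variety $A$, of dimension $m$. Let $h(M_1,M_2)$ be its Hilbert function, and put $h=h(2M,M)$. Since $A$ has bounded degree, $h(M_1,M_2)=(M_1H+M_2H')^m\cdot A/m!+O(M^{m-1})$ uniformly for $M_1,M_2\leq2M$. Below, $o(1)$ refers to $M\to\infty$ and is uniform in everything else.

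\begin{lem}\label{lem:box}
Let $y=(d-1)\mu\in[0,1]$, and take a $\mu$-box. There is a basis $F_1,\dots,F_h$ of the forms of bidegree $(2M,M)$ on $A$, with integer coefficients $O_M(1)$, that has the following property. On $h$-tuples of points of $A$ in the box, $\det(F_k(u_s,\tau_s))$ agrees with a function on $(0,1)^{dh}$ whose derivatives of any order $r\geq0$ are
\[\ll_{M,\mu,r}X^{-Mh(G-o(1))},\qquad G=\frac{1-y}{m+1}+1.003\,y.\]
\end{lem}
\begin{proof}
Put $\xi=y/2$ if $A$ is of kind (iv), and $\xi=y$ otherwise. Write $\tau=X^{\xi-1}\tau'$. Choose a basis consisting of monomials times powers of $Q$, adapted to the filtration by powers of $Q$, and clear denominators. The exponents of $Q$ add up to
\[\sum_{k\geq1}h(2M-2k,M-k)=(1+o(1))\frac{Mh}{m+1}.\]
Since $Q(u,\tau)=\tau$, extracting the powers of $X^{\xi-1}$ contributes $(1-\xi)/(m+1)$ to $G$. If $y=0$, we are done.

Let $y>0$. Restrict $u$ to the linear span of $Y$, and move the origin to a point of $Y$ in the cube. The remaining entries are holomorphic and bounded on a fixed polydisc in $(u,\tau')$. On the box, $u\ll X^{-\mu}$ and $\tau'\ll X^{-\xi}$.

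For kind (i) there are $m-1$ variables $u$, and we put $m_0=1$. Otherwise there are $m$ of them, and $A$ satisfies an equation $\Phi(u,\tau')=0$. It is enough to prove the bound along a subsequence of any given sequence of data with $X\to\infty$. We claim that, along a subsequence, a multiple of $\Phi$ converges to a function $\Phi_\infty$ such that
\begin{itemize}
\item $\Phi_\infty(u,0)$ has order at most $m_0$ at the origin, or
\item $A$ is of kind (iv), and $\Phi_\infty$ is $\tau'$ times a unit.
\end{itemize}
Here $m_0=\deg Y$ for cylinders, $m_0=1$ and $3$ for bidegrees $(0,1)$ and $(1,1)$, and $m_0=2$ for kind (iv).

Scale the $\alpha_l$ so that the origin is $(1,\dots,1)$. The claim is clear for cylinders and for bidegree $(0,1)$. For bidegree $(1,1)$, put $\alpha_l=e^{v_l}$ and consider $\sum c_{ab}e^{v_a-2v_b}$. For $a\neq b$, the coefficients of $v_av_b$ and $v_a^2v_b$ are $-2(c_{ab}+c_{ba})$ and $2c_{ba}-c_{ab}$. So vanishing to order $4$ forces $c_{ab}=0$, and then $c_{aa}=0$ as well.

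For kind (iv), $\Phi=\Phi_0-\tau\Phi_1$, where $\Phi_0=\sum c_l\alpha_l^{-2}$, $\Phi_1=\sum c_l\theta_l\alpha_l^{-2}$ and $\max|c_l|=1$. Let the $c_l$ and the hyperplane $Y$ converge. If the limit of $\Phi_0$ has order at least $3$, then in the limit $\sum c_l=0$, and the quadratic form $\sum c_lv_l^2$ vanishes on the hyperplane. So, after renumbering, $c$ tends to a multiple of $(1,-1,0,0,0,0)$ and $Y$ tends to $\alpha_1=\alpha_2$. In particular, $\Phi_1$ tends to a unit.

Set $\alpha_2=1$. On $Y$ we have $\alpha_1^{-2}=1+\eta g$, where $\eta\to0$ and $g$ tends to a non-zero linear form in $\alpha_3-1,\dots,\alpha_6-1$. Hence $\Phi_0$ is a combination of $1,g,\alpha_3^{-2},\dots,\alpha_6^{-2}$. Any normalised limit of such combinations has order at most $2$. We get the second alternative if $\Phi_0=o(X^{\xi-1})$, and the first otherwise. The claim follows.

By the claim, there is a monomial $\mathfrak n$ with the following property. Modulo $\Phi$ and terms of any given high order, each entry is a bounded linear combination of monomials not divisible by $\mathfrak n$. Here $\mathfrak n$ is a monomial in $u$ of degree at most $m_0$, or $\mathfrak n=\tau'$ in the second alternative. Indeed, this spanning property holds for $\Phi_\infty$, and it is an open condition. For kind (i) we simply use all monomials.

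Give $u$ weight $\mu$ and $\tau'$ weight $\xi$. The number of permitted monomials of weight at most $W$ is asymptotically at most $m_0W^m/(m!\,\mu^{m-1}\xi)$. For kind (iv), both alternatives are covered by taking $m_0=5/2$. Expand the determinant by columns. Terms with a repeated monomial vanish, and terms with a remainder are negligible. The weights of $h$ distinct permitted monomials add up to at least
\[(1-o(1))\,Mh\,\frac m{m+1}\Bigl(\frac{\Delta_1\mu^{m-1}\xi}{m_0}\Bigr)^{1/m}.\]
For kinds (i)--(iii), B\'ezout's theorem and \eqref{eq:cyl} give these lower bounds for $\Delta_1/m_0$:
\[\begin{array}{c|ccccc}
&m=2&3&4&5&6\\\hline
d=3&6&24&&&\\
d=4&8&40&160&&\\
d=5&10&56&280&1120&\\
d=6&12&72&340&2016&8064
\end{array}\]
Each exceeds $1.003^m(d-1)^{m-1}(1+1/m)^m$, as required. For kind (iv), $\Delta_1\geq1120$, and the total is at least $(1-y)/5+(\frac1{10}+\frac4{25}1120^{1/4})y\geq G$.
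\end{proof}

\section{Determinants over many clusters}\label{sec:clusters}

Suppose that the points in a determinant come in groups, each lying on its own subvariety. If each group is tightly clustered, the determinant is small, even when different groups are far apart. The conditions \eqref{eq:large} make this gain about as good as that from shrinking the box.

Call a subset of a variety \emph{dense} if every form of bidegree $(2M,M)$ vanishing on it vanishes on the variety. Let $Z_1,Z_2,\dots\subset A$ be finitely many varieties whose union is dense in $A$. Assume that they are all graphs or all cylinders, that their images $Y_s$ have the same dimension $e'\geq1$, and that they satisfy \eqref{eq:large} with the same $b$. Let $R_s(M_1,M_2)$ be the restriction to $Z_s$ of the space of forms of bidegree $(M_1,M_2)$ vanishing on $Z_1,\dots,Z_{s-1}$. By density,
\begin{equation}\label{eq:sum}
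\sum_s\dim R_s(M_1,M_2)=h(M_1,M_2)\qquad(M_1\leq2M,\ M_2\leq M).
\end{equation}
Put $h_s=\dim R_s(2M,M)$.

\begin{lem}\label{lem:cluster}
There are arbitrarily large $M$, independent of $A$ and the $Z_s$, for which the following holds. Consider $\det(F_k)$ at $h$ points, of which $h_s$ vary on $Z_s$ for each $s$. It vanishes to order at least
\[1.0002\,\frac m{m+1}\,e'Mh\]
along the locus where the points of each group coincide (for graphs), or have the same image in $Y_s$ (for cylinders). Orders are taken on resolutions of the $Z_s$ or the $Y_s$, respectively.
\end{lem}
\begin{proof}
Set $\alpha_1=1$ and $\beta_l=(n-\theta_l)/\alpha_l^2$. Expand functions on $Z_s$ in $e'$ local parameters $\alpha_l-\mathrm{const}$, at a general point of $Z_s$ or $Y_s$. Record the leading exponent in $\mathbb N^{e'}$, in graded lexicographic order. For a cylinder, the leading coefficient is a polynomial in $n$ of degree at most $M_2$; record its degree too.

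The values taken on $R_s(M_1,M_2)$ form sets $\mathcal A_{s,t}\subset\mathbb N^{e'}$, indexed by the degree $t$, of total size $\dim R_s(M_1,M_2)$. For graphs, only $t=0$ occurs. Put
\[\Psi(M_1,M_2)=\sum_{s,t}|\mathcal A_{s,t}|^{1+1/e'}.\]
In a suitable basis the determinant is block triangular, with one block for each $R_s(2M,M)$. Its order of vanishing is thus at least the sum of the total degrees of all the exponents. Comparing with a simplex, this is at least
\begin{equation}\label{eq:order}
\frac{e'}{e'+1}(e'!)^{1/e'}\Psi(2M,M)-O(h).
\end{equation}

Let $\lambda$ be the threshold in \eqref{eq:large} belonging to $b$, and let $k$ be a large multiple of $100$. A projective variety of dimension $e$ and degree $g$ has Hilbert function at least $\binom{x+e+1}{e+1}-\binom{x-g+e+1}{e+1}$ in degree $x$, the second term being zero for $x<g$ \cite{So}. So the forms of bidegree $(2k,bk)$ on $Z_s$ give, for some single degree $t$, a set $\mathcal B$ of exponents with
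\[(e'!\,|\mathcal B|)^{1/e'}\geq(\lambda-\epsilon_k)k.\]
Here $\epsilon_k\to0$ as $k\to\infty$, uniformly in $Z_s$. The forms of bidegree $(200,100b)$ give all of $\{0,1\}^{e'}$, again for a single $t$. Exponents add under multiplication, and the Brunn--Minkowski inequality gives
\[|\mathcal A+\mathcal B+\{0,1\}^{e'}|^{1/e'}\geq|\mathcal A|^{1/e'}+|\mathcal B|^{1/e'}\]
for non-empty $\mathcal A$. By \eqref{eq:sum}, adding $(k+100)(2,b)$ to the bidegree therefore increases $\Psi$ by at least
\[(e'+1)(e'!)^{-1/e'}(\lambda-\epsilon_k)\,k\,h(M_1,M_2).\]

Take $M$ to be a large multiple of $k+100$, and go from $(0,(1-b)M)$ to $(2M,M)$ in such steps. Then \eqref{eq:order} is at least $(\lambda\sigma_b-\epsilon')\frac m{m+1}e'Mh$, where $\epsilon'$ is as small as we like and
\[\sigma_b=\frac{m+1}{m\,\Delta_1(A)}\int_0^1\bigl(2(1-x)H+(1-bx)H'\bigr)^m\cdot A\;dx.\]

It remains to check that $\lambda\sigma_b>1.0002$. We have $\sigma_1=1/m\geq1/d$, which settles $b=1$. In general, the integrand divided by $\Delta_1(A)$ is a weighted mean of the functions $(1-x)^a(1-bx)^{m-a}$. The mean value of $a$ is at most $3$ for every special $A$. This is clear for $m\leq3$ and for cylinders with $m=4$. It follows from B\'ezout's theorem for $m\geq d-1$, and from $\delta_0=1$, $\delta_2\geq24$ for kind (iv). Since $1-bx\geq(1-x)^b$, Jensen's inequality gives
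\[\sigma_b\geq\frac{m+1}{m\,(4+b(m-3))}.\]
This suffices for $b=1/100$, and for $b=1/2$ when $m\leq5$. If $m=6$, then $A=V$, and the weights for $a=1,\dots,5$ are $6,60,120,60,6$, divided by $252$. Integrating gives $\sigma_{1/2}=10625/48384$, and $94.5^{1/3}\sigma_{1/2}>1.00023$.
\end{proof}

\section{Trees of clusters. Conclusion.}

Fix $M$ as in Lemma \ref{lem:cluster}. Take it so large that the $o(1)$ in Lemma \ref{lem:box} is below $10^{-5}$, and that special varieties are cut out by forms of bidegree $(2M,M)$. Fix $r$ large in terms of $M$, and a small $\epsilon>0$.

Call a $C^r$ map $\chi$ between open unit cubes \emph{contracting} if each component satisfies $\sum_{1\leq|a|\leq r}\sup|\partial^a\chi_k|/a!\leq1$. Such maps are closed under composition. Let $Z$ have dimension $e$, and let $e'=\dim Y$. A \emph{chart} on $Z$ is a semialgebraic map from $(0,1)^e$ to $Z(\mathbb R)$, written in the coordinates $(u,\tau)$, in which $u$ depends only on the first $e'$ variables. An \emph{$\eta$-cell} of a chart is obtained by restricting these $e'$ variables to a cube of side $X^{-\eta}$ and rescaling.

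We use the cellular form of the Yomdin--Gromov lemma \cite{BN}. It states that a semialgebraic subset of a unit cube, of bounded complexity, is the union of the images of $O(1)$ semialgebraic maps of bounded complexity and $C^r$ norm at most $1$. Each map is defined on a product of unit intervals and points. Its $k$th component depends only on the first $k$ variables, and is strictly increasing in the $k$th when that ranges over an interval.

It follows that, if $\psi$ and $Z$ have bounded complexity, then $Z\cap\operatorname{im}\psi$ is covered by $O(1)$ charts $\psi\circ\chi$ with $\chi$ contracting. To see this, choose a semialgebraic section of $\psi$ over $Z\cap\operatorname{im}\psi$. Apply the lemma to the set of pairs $(u(\psi(x)),x)$ with $x$ in the section. Then subdivide, and add dummy variables if needed.

We define \emph{trees in $\psi$} recursively. A point of $S\cap\operatorname{im}\psi$ is a tree of dimension $0$ and weight $0$. A tree of dimension $e>0$ consists of:
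\begin{itemize}
\item a large variety $Z$ of dimension $e$, with a value of $b$ satisfying \eqref{eq:large};
\item an $\eta$-cell of a chart $\psi\circ\chi$ on $Z$, with $\chi$ contracting and $\eta\in\epsilon\Z\cap[0,2]$;
\item finitely many trees in that cell, of dimension less than $e$ and all of one type, whose points together are dense in $Z$.
\end{itemize}
Its \emph{type} is $(e,e',b,\eta)$ followed by the type of its subtrees. Its \emph{weight} is $e'\eta$ plus their common weight. There are $O(1)$ types.

\begin{prop}\label{prop:sparse}
Let $X$ be large. Take a family of trees in a $\mu$-box, of one type and of weight $w\geq\kappa-(d-1)\mu$, whose points lie on a special variety $A$. Then these points are not dense in $A$. Moreover, every tree in the $0$-box has weight less than $\kappa$.
\end{prop}
\begin{proof}
Enlarging the box, we may assume $y=(d-1)\mu\leq1$. Suppose that the points are dense. List them tree by tree, and subtree by subtree. Keep each point that imposes a new condition on forms of bidegree $(2M,M)$. We obtain $h$ points at which $\det(F_k(\alpha,\beta))$ is a non-zero integer. Hence $|\det F_k(u_s,\tau_s)|\gg X^{-Mh}$.

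Start with the bound of Lemma \ref{lem:box}, and descend the trees one level at a time. The varieties at a given level lie in $A$. The points of each are dense in it, so exactly $h_s$ points were kept on the $s$th one. Passing to their charts preserves the bound on derivatives, up to a constant.

In these charts, the determinant vanishes to the order $\Theta$ given by Lemma \ref{lem:cluster} wherever the first $e'$ variables agree within each group. Indeed, a chart lifts smoothly to a resolution on a dense open set, and the vanishing extends by continuity. By Taylor's theorem, passing to the $\eta$-cells gains a factor $X^{-\eta\Theta}$, at the cost of $O(Mh)$ derivatives. In the end the determinant is $\ll X^{-Mh(G'-10^{-5})}$, where
\[G'=\frac{1-y}{m+1}+1.003\,y+1.0002\,\frac m{m+1}\,w\geq1+\frac m{m+1}(1.0002\kappa-1)>1.00006.\]
This is a contradiction.

For the last claim, take a tree of weight at least $\kappa$, with top variety $Z$. For non-zero $\gamma\in\mathcal O_K$, the map $(\alpha,\beta)\mapsto(\gamma\alpha,N(\gamma)^2\gamma^{-2}\beta)$ preserves $V$, $n$, integrality and all degrees. There is a finite set of $\gamma$, depending only on $M$ and $K$, such that the translates of any point of $S$ are dense in its fibre of $n$. A form vanishing on all translates of the points of the tree vanishes on all translates of $Z$, and hence on the general fibre of $n$. So these translates are dense in $V$. For $\mu=0$, the argument above uses only that $\tau\ll1/X$ and that all $|\alpha_a/\alpha_b|\asymp1$. It therefore applies to the translated trees, and gives the same contradiction.
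\end{proof}

It remains to show that a large set of points must contain a tree of large weight.

\begin{prop}\label{prop:count}
Let $Z\subset V$ be small, of dimension $e$. Let $\psi$ be a semialgebraic map of bounded complexity from a cube into a $\mu$-box, where $\mu\in\epsilon\Z$, $0\leq\mu\ll1$. Let $S'\subset S\cap Z\cap\operatorname{im}\psi$ and $w>0$. Suppose that every tree in $\psi$ of dimension at most $e$, with points in $S'$, has weight less than $w$. Then
\[|S'|\ll X^{O(\epsilon)}\bigl(X^w+X^{\kappa-(d-1)\mu}\bigr),\]
where the constant in the exponent is absolute.
\end{prop}
\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. We may assume $w\leq1$. By Lemma \ref{lem:adm} and Proposition \ref{prop:class}, we may assume that $Z$ is large or special. A non-dense subset of $S\cap Z$ lies on $O(1)$ small varieties of lower dimension, by Cramer's rule.

Let $Z$ be large, and work in one of the $O(1)$ charts covering $S'$. We remove points in stages $\eta=\epsilon,2\epsilon,\dots$, using nested coverings by $O(X^{e'\eta})$ $\eta$-cells. After stage $\eta$, no $\eta$-cell will contain a tree of dimension less than $e$ and weight at least $w-e'\eta$ made of remaining points. This holds for $\eta=0$ by hypothesis.

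At stage $\eta$, take a cell and a type of dimension less than $e$ and weight at least $w-e'\eta$. The remaining points lying in trees of that type are not dense in $Z$. Otherwise these trees would form a tree in $\psi$ of weight at least $w$. So the points lie on $O(1)$ small varieties of lower dimension. Remove all remaining points of the cell on those varieties. By the previous stage and the inductive hypothesis, their number is
\[\ll X^{O(\epsilon)}\bigl(X^{w-e'(\eta-\epsilon)}+X^{\kappa-(d-1)(\mu+\eta)}\bigr),\]
since the cell lies in a $(\mu+\eta)$-box. As $e'\leq d-1$, the sum over all cells is acceptable. We stop as soon as $e'\eta\geq w$. Single points then count as trees of the forbidden weight, so no points remain.

Let $Z$ be special, and put $w'=\kappa-(d-1)\mu$. We run the same procedure with $(\mu+\eta)$-boxes in place of cells, $d-1$ in place of $e'$, and $w'$ in place of $w$. Non-density now comes from Proposition \ref{prop:sparse}. This time we also need a stage $\eta=0$. The points removed at that stage are counted by the inductive hypothesis with the original $\psi$ and $w$.
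\end{proof}

Apply Proposition \ref{prop:count} to $Z=V$ and the $0$-box, with $w=\kappa$. Its hypothesis holds by Proposition \ref{prop:sparse}. We get $|S|\ll X^{\kappa+O(\epsilon)}$, which proves Proposition \ref{prop:tail}.

\begin{proof}[Proof of main theorem]
Let $E$ be the set of $n\leq N$ such that $k^2\mid f(n)$ for some square-free $k>N^{1/4}$. Suppose first that $k$ has a prime factor $q>N^{1/2}$. For $N$ large, $q^2$ then divides the value of a single irreducible factor of $f$, and Proposition \ref{prop:tail} applies. Otherwise $k$ has a divisor in $(N^{1/4},N^{3/4}]$. Since $f$ has $O(k^\epsilon)$ roots modulo $k^2$ for square-free $k$, such divisors account for $O(N^{3/4+\epsilon})$ values of $n$. Hence $|E|\ll N^{\kappa+\epsilon}$.

Now let $\mu$ denote the M\"obius function. By the divisor bound, for any set $\mathcal N$ of positive integers up to $N$,
\[|\{n\in\mathcal N:f(n)\text{ square-free}\}|=\sum_{k\leq N^{1/4}}\mu(k)\,|\{n\in\mathcal N:k^2\mid f(n)\}|+O(N^{\kappa+\epsilon}).\]
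Taking all integers up to $N$ gives \eqref{eq:ints}. For the primes, use the Siegel--Walfisz theorem when $k\leq(\log N)^{2A}$. For larger $k$, use the trivial bound $O(k^\epsilon N/k^2)$. Completing the sum over $k$ to an Euler product gives \eqref{eq:primes}.
\end{proof}

\end{document}
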